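\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{thmintro}{Theorem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\del}{\partial}
\newcommand{\delbar}{\bar{\partial}}
\newcommand{\AdS}{\mathrm{AdS}}
\newcommand{\Ein}{\mathrm{Ein}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}

\title{Rigidity and integrality of closed anti-de Sitter 5-manifolds}
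\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent For a compact quotient $\Gamma\backslash\AdS^5$ of anti-de Sitter space with Zariski dense $\Gamma$, the group $H^1(\Gamma,\mathfrak{so}(4,2))$ vanishes. Hence the known deformations of the standard examples are the only deformations of closed anti-de Sitter 5-manifolds. Moreover, such a $\Gamma$ is virtually a thin subgroup of an arithmetic group, and there are only finitely many torsion-free ones of bounded Euler characteristic. The proof computes the cohomology of $\Gamma$ from a Dolbeault complex on a projective surface.
\end{abstract}

\section{Introduction}
We study the deformations of compact quotients $\Gamma\backslash\AdS^5$. Here $\AdS^{d}$ is the quadric of vectors of square $-1$ in $\R^{d-1,2}$, and $\Gamma\subseteq O(4,2)$ is a discrete subgroup acting properly and cocompactly. By Klingler \cite{Kli96} and Zeghib \cite{Zeg}, every closed Lorentzian 5-manifold of constant curvature $-1$ is of this form up to finite covers.\\

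In dimension three, compact quotients have large deformation spaces \cite{Gol,Kas}. In dimension $2n+1\geq 5$, the basic examples are the \emph{standard} ones of Kulkarni \cite{Kul}, for which $\Gamma$ is virtually a lattice in $U(n,1)$. These can only be deformed by twisting with a character into the centre of $U(n,1)$. This follows from the vanishing theorem of Raghunathan \cite{Rag}, see also \cite{Kli11}.

Zeghib \cite{Zeg} showed that in these dimensions a non-standard $\Gamma$ is Zariski dense, meaning that its Zariski closure contains $SO_0(2n,2)$. He conjectured that this case does not occur, see also \cite{BBD}. The vanishing theorems for lattices do not apply to such a group. So the question whether all compact quotients are rigid (\cite[Question 1.2]{KT} for this space) has remained open. Our first result answers it in dimension five.

\begin{thmintro}\label{thm: rigid}
Let $\Gamma\subseteq O(4,2)$ be a Zariski dense discrete subgroup acting properly and cocompactly on $\AdS^5$. Then
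\[H^1(\Gamma,\mathfrak{so}(4,2))=0.\]
In particular, $\Gamma$ is locally rigid.
\end{thmintro}

This is proved in section \ref{sec: van}. We use the theorem of Kassel and Tholozan \cite{KT} that $\Gamma$ is an Anosov subgroup. Its limit set lies in $\C\PP^3$, and section \ref{sec: fill} shows that it bounds a complex surface on which $\Gamma$ acts cocompactly. The group $H^1(\Gamma,\mathfrak{so}(4,2))$ is then computed by a Dolbeault complex, which splits according to weights. Each summand vanishes because of the positivity of one of three line bundles.\\

For lattices, rigidity comes with integrality and finiteness. The same is true here.

\begin{thmintro}\label{thm: arith}\mbox{}
\begin{enumerate}
\item Let $\Gamma$ be as in Theorem \ref{thm: rigid}. The eigenvalues of its elements are algebraic integers. There are a totally real number field $k$ and a $k$-form $\mathbf G$ of the adjoint group of $SO(4,2)$ such that a finite index subgroup of $\Ad\Gamma$ lies in $\mathbf G(\mathcal O_k)$, with infinite index.
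\item For every $C$, there are only finitely many conjugacy classes of torsion-free $\Gamma\subseteq SO_0(4,2)$ as in Theorem \ref{thm: rigid} with Euler characteristic $\chi(\Gamma)\leq C$.
\end{enumerate}
\end{thmintro}

We do not address here whether Zariski dense $\Gamma$ exist.

Several ingredients have well-known models. Lemma \ref{lem: shadow} is a shadow lemma in the sense of Sullivan, and is close to the volume estimates of Pozzetti, Sambarino and Wienhard \cite{PSW}. Lemma \ref{lem: closed} is a weak form of the shear-free condition in Kerr's theorem \cite{PR}. The use of moment conditions and of the shock wave equation to find a complex variety with given boundary is due to Harvey and Lawson \cite{HL} and to Dolbeault and Henkin \cite{DH}. Their theorems need more regularity than is known for our limit set. A relation between Anosov representations and variations of Hodge structure over curves was found by Filip \cite{Fil}.

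\section{Preliminaries}\label{sec: prelim}
\subsection{Compact Quotients and Limit Sets}
Let $V=\C^4$, with the Euclidean norm $|\cdot|$ and the Hermitian form $h=\operatorname{diag}(1,1,-1,-1)$. The group $G=SU(2,2)$ acts on a real form $\R^{4,2}$ of $\bigwedge^2V$, and this makes it a double cover of $SO_0(4,2)$. We write the singular values of $g\in G$ as
\[\|g\|\geq\tau(g)\geq\tau(g)^{-1}\geq\|g\|^{-1}.\]
On $\R^{4,2}$ its singular values are $\|g\|\tau(g)$, $\|g\|/\tau(g)$, and four numbers that are at most $1$.

The sign of $h$ divides $\PP=\PP(V)$ into two open sets $\PP^\pm$ and a real hypersurface $N$, whose Levi form has signature $(1,1)$. A projective line is \emph{null} if $h$ vanishes on it, and \emph{hyperbolic} if $h$ has signature $(1,1)$ on it. It is \emph{semi-positive} or \emph{semi-negative} if $h$ has rank one and that sign on it.

Null lines are the points of the projectivised null cone $\Ein$ of $\R^{4,2}$, which is a 4-manifold. The null lines through a point of $N$ form a real projective line in $\Ein$. This identifies $N$ with the space of isotropic planes of $\R^{4,2}$. In formulas involving norms, points of $\PP$ and of $\Ein$ stand for unit representatives.

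Restriction to a subgroup of finite index is injective on cohomology with real coefficients. By Selberg's lemma we may therefore assume, until the end of section \ref{sec: van}, that $\Gamma$ is a torsion-free Zariski dense subgroup of $G$ acting properly and cocompactly on $\AdS^5$.

By \cite[Introduction]{KT}, $\Gamma$ is word hyperbolic, has cohomological dimension $4$, and is Anosov with respect to the stabiliser of a point of $N$. That is, it is projective Anosov in $SL(V)$. We say that $\gamma\in\Gamma$ is \emph{$c$-aligned} with $x\in N$ if
\[|\gamma y|\geq c\|\gamma\|,\qquad\text{where } y=\gamma^{-1}x.\]
The following are standard properties of projective Anosov groups, see \cite{BPS}.
\begin{enumerate}
\item[(A1)] We have $\|\gamma\|/\tau(\gamma)\to\infty$ as $\gamma\to\infty$. The longest axes of the images of the unit ball accumulate on a compact $\Gamma$-invariant set $\Lambda\subseteq N$, on which $\Gamma$ acts minimally. Distinct $x,x'\in\Lambda$ satisfy $h(x,x')\neq0$.
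\item[(A2)] There is $c_0>0$ such that for all $x\in\Lambda$ and $0<r\leq1$, some $\gamma$ is $c_0$-aligned with $x$ and satisfies $r\leq\|\gamma\|^{-2}\leq r/c_0$.
\item[(A3)] For every $c>0$ there is $c'>0$ with the following property. If $\gamma$ and $\gamma'$ are $c$-aligned with $x\in\Lambda$ and $\|\gamma'\|\leq\|\gamma\|$, then $\gamma'^{-1}\gamma$ is $c'$-aligned with $\gamma'^{-1}x$.
\end{enumerate}
The last two hold because the elements aligned with $x$ are those within bounded distance of a geodesic ray from $1$ to $x$, and the norm is multiplicative along geodesics up to a bounded factor.

Since $\Gamma$ is Zariski dense, it contains an element $\gamma_0$ whose four eigenvalues have distinct moduli \cite{Pra}. The attracting fixed points of the conjugates of $\gamma_0$ are dense in $\Lambda$.

\begin{lem}\label{lem: spread}
Every null line $E$ meets $\Lambda$ in exactly one point $\pi(E)$. The map $\pi:\Ein\to\Lambda$ is continuous.
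\end{lem}
\begin{proof}
Uniqueness follows from (A1). For existence, choose $p_n\in\AdS^5$ converging projectively to $E$, and write $p_n=\gamma_nq_n$ with $q_n$ bounded. The quadratic form of $\R^{4,2}$ is positive semidefinite on the span of the four smallest singular directions of $\gamma_n$. So $q_n$ stays at a definite distance from this span. The other two singular values tend to infinity. Hence $E$ lies in a limit of the isotropic planes spanned by the two longest axes of $\gamma_n$, and such a limit is a point of $\Lambda$. Finally, $\pi$ has closed graph.
\end{proof}

\begin{lem}\label{lem: unique}
Let $U\subseteq\PP$ be a connected open set meeting $\Lambda$. A holomorphic function $f$ on $U$ that vanishes on $U\cap\Lambda$ is zero.
\end{lem}
\begin{proof}
Take a conjugate $\gamma$ of $\gamma_0$ with attracting point $x^+\in U$ and repelling point $x^-$. On the affine chart $\PP\setminus(x^-)^\perp$ centred at $x^+$, it acts as a diagonal linear contraction. Suppose $f\neq0$. Then suitable multiples of $f\circ\gamma^n$ converge along a subsequence to a non-zero polynomial, formed from the monomials of $f$ that decay most slowly. This polynomial vanishes on $\Lambda\setminus\{x^-\}$. So the complex Zariski closure of $\Lambda$ is a proper $\Gamma$-invariant subvariety of $\PP$. This is impossible, since $\Gamma$ is Zariski dense in $SL(V)$.
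\end{proof}

\subsection{Higgs Bundles}
Let $S$ be a compact connected K\"ahler surface, with tangent bundle $T$, cotangent bundle $\Omega$ and canonical bundle $K$. A polarised complex variation of Hodge structure on $S$ has an associated Higgs bundle $(\cH=\bigoplus\cH^j,\theta)$, with $\theta:\cH^j\to\Omega\otimes\cH^{j-1}$ \cite{Sim88,Sim92}. For the Chern connection $\nabla$ of the Hodge metric and its curvature $\Theta$, flatness gives
\begin{equation}\label{eq: hitchin}
d^\nabla\theta=0,\qquad\langle\Theta(v,\bar v)e,e\rangle=|\theta_ve|^2-|\theta_v^*e|^2.
\end{equation}
The Dolbeault complex $(\Omega^\bullet\otimes\cH,\theta)$ is the direct sum of the complexes
\[C_j(\cH)=\big[\,\cH^j\to\Omega\otimes\cH^{j-1}\to K\otimes\cH^{j-2}\,\big].\]
By Deligne (see \cite[\S2]{Zuc}), the first cohomology of the local system carries a Hodge structure whose pieces are the hypercohomology groups $\mathbb H^1(C_j(\cH))$. If the variation is real of weight zero, complex conjugation exchanges the pieces $j$ and $1-j$.

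We need the following variant of Kodaira--Saito vanishing, cf.\ \cite{Ara}.

\begin{lem}\label{lem: kodaira}
Let $A$ be a Hermitian holomorphic line bundle on $S$ whose curvature form $\alpha$ is semipositive, and positive at one point. Then $\mathbb H^1(C_j(\cH)\otimes A^{-1})=0$ for all $j$.
\end{lem}
\begin{proof}
On forms with values in $\cH\otimes A^{-1}$, put $D''=\delbar+\theta$ and $D'=\nabla^{1,0}+\theta^*$. The curvature of $D'+D''$ is that of $A^{-1}$. The K\"ahler identities for Higgs bundles \cite[Lemma 3.1]{Sim88} give
\[\Delta''=\Delta'+[-\alpha,\Lambda_\omega],\]
where $\Lambda_\omega$ is contraction with the K\"ahler form. Diagonalise $\alpha$ at a point, with eigenvalues $\alpha_1,\alpha_2$. The commutator acts on $dz_1,d\bar z_1$ by $\alpha_2$, and on $dz_2,d\bar z_2$ by $\alpha_1$. So a $\Delta''$-harmonic 1-form vanishes on the open set where $\alpha>0$. By unique continuation it is zero.
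\end{proof}

\section{Filling the Limit Set}\label{sec: fill}
We call a smooth complex surface in $\PP^-$ \emph{spacelike} if $h$ has signature $(+,+,-)$ on each of its projective tangent planes. This section proves:

\begin{prop}\label{prop: surface}
After possibly replacing $h$ by $-h$, there is a contractible spacelike complex surface $\Sigma\subseteq\PP^-$ that is invariant under the stabiliser of $\Lambda$ in $G$. The group $\Gamma$ acts freely, properly and cocompactly on $\Sigma$.
\end{prop}

\subsection{The Size of the Limit Set}
For $x,x'\in\Lambda$ put $\rho(x,x')=|h(x,x')|$, and let $B(x,r)=\{x'\in\Lambda:\rho(x,x')<r\}$. By (A1) and compactness, $\rho(x,x')$ is small if and only if $x$ and $x'$ are close. We have
\begin{equation}\label{eq: rho}
\rho(\gamma y,\gamma y')=\frac{\rho(y,y')}{|\gamma y|\,|\gamma y'|}.
\end{equation}
Let $m$ be the probability measure on $\Ein$ that is invariant under $S(U(2)\times U(2))$, and let $\mu=\pi_*m$. The Jacobian of $\gamma$ with respect to $m$ at $E$ is $|\gamma E|^{-4}$.

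\begin{lem}\label{lem: shadow}
Fix $c>0$ and let $\varepsilon>0$ be sufficiently small. If $\gamma$ is $c$-aligned with $x\in\Lambda$ and $y=\gamma^{-1}x$, then
\begin{equation}\label{eq: balls}
\gamma B(y,c^2\varepsilon/2)\subseteq B(x,\varepsilon\|\gamma\|^{-2})\subseteq\gamma B(y,\varepsilon).
\end{equation}
The $\mu$-measure of each of these sets is comparable to $\|\gamma\|^{-4}\tau(\gamma)^2$, with constants depending only on $c$ and $\varepsilon$.
\end{lem}
\begin{proof}
For small $\varepsilon$ we have $|\gamma y'|\geq c\|\gamma\|/2$ on $B(y,\varepsilon)$. So \eqref{eq: balls} follows from \eqref{eq: rho}.

For the measure we may ignore finitely many $\gamma$, and hence assume that $\|\gamma\|/\tau$ is large, where $\tau=\tau(\gamma)$. The Cartan decomposition gives an orthonormal basis $e_1,\dots,e_4$ of singular vectors of $\gamma$, in decreasing order, in which $h$ is antidiagonal. Every $y'\in B(y,\varepsilon)$ has its first coordinate bounded away from zero.

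Let $E$ be a null line through such a $y'$, with Pl\"ucker coordinates $E_{ij}$. If $E_{12}=E_{13}=0$, then $E$ contains $e_4$, which is not orthogonal to $y'$. By compactness, $|E_{12}|+|E_{13}|$ is therefore bounded below. It follows that $|\gamma E|$ is comparable to $\|\gamma\|(\tau|E_{12}|+\tau^{-1})$.

Up to a constant phase, $E_{12}$ is a real linear form on $\R^{4,2}$. It has $0$ as a regular value on the part of $\Ein$ where $E_{13}\neq0$, and it vanishes somewhere on the projective line $\pi^{-1}(y)$. The set $\pi^{-1}B(y,c^2\varepsilon/2)$ contains a neighbourhood of definite size of this line. So the integral of $|\gamma E|^{-4}$ over $\pi^{-1}B(y,c^2\varepsilon/2)$, or over $\pi^{-1}B(y,\varepsilon)$, is comparable to
\[\|\gamma\|^{-4}\int_0^1(\tau t+\tau^{-1})^{-4}\,dt\;\asymp\;\|\gamma\|^{-4}\tau^2.\qedhere\]
\end{proof}

Combining the lemma with (A2) gives three facts, for a constant $C$.
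\begin{itemize}
\item Any $x',x''\in B(x,r)$ satisfy $\rho(x',x'')\leq Cr$, by \eqref{eq: rho} and \eqref{eq: balls}. So $\rho$ is a quasi-metric.
\item The measure $\mu$ is doubling.
\item The ratio $D(x,r)=\mu(B(x,r))/r^2$ is at least $1/C$ for $r\leq1$.
\end{itemize}
In particular, Vitali's covering lemma and Lebesgue's density theorem hold in $(\Lambda,\rho,\mu)$.

\begin{lem}\label{lem: cover}
Every compact set $Z\subseteq\Lambda$ has finite covers by balls $B(x_i,r_i)$, with $x_i\in Z$, for which $\sum r_i^2$ is arbitrarily small.
\end{lem}
\begin{proof}
Let $Z_t=\{x\in\Lambda:D(x,r)\leq t\text{ for all }r\leq1\}$. We claim that $\mu(Z_t)=0$.

The powers $\gamma_0^n$ are uniformly aligned with their attracting point, and $\tau(\gamma_0^n)\to\infty$. The same holds for each conjugate of $\gamma_0$. By Lemma \ref{lem: shadow}, $D(z,\cdot)$ is thus unbounded near $0$ for a dense set of $z$. Fix $\varepsilon$ as in that lemma for $c=c_0$. For any $t'$, there is then a finite family of balls $B(z,s)$ with $D(z,s)\geq t'$ such that every ball of radius $c_0^2\varepsilon/2$ contains one of them.

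Let $x\in Z_t$, and let $\gamma$ be $c_0$-aligned with $x$ and of large norm. By Lemma \ref{lem: shadow}, $\tau(\gamma)$ is bounded in terms of $t$. Choose a ball $B(z,s)\subseteq B(\gamma^{-1}x,c_0^2\varepsilon/2)$ from the family. Its image under $\gamma$ lies in $B(x,\varepsilon\|\gamma\|^{-2})$. This image has $\rho$-diameter at most $Cs\|\gamma\|^{-2}$, with $C$ independent of $t'$, and measure at least $\|\gamma\|^{-4}\tau(\gamma)^{-4}t's^2$. If $t'$ is large in terms of $t$, it is therefore disjoint from $Z_t$. It also fills a definite fraction of $B(x,\varepsilon\|\gamma\|^{-2})$. So no point of $Z_t$ is a density point, which proves the claim.

Now let $\delta>0$, and choose an open set $O\supseteq\bigcup_tZ_t$ with $\mu(O)<\delta$. Each point of $Z\cap O$ is the centre of a ball $B\subseteq O$ of radius $r$ with $r^2\leq C\mu(B)$. Each point of $Z\setminus O$ is the centre of a ball with $r^2\leq\delta\mu(B)$. By Vitali's lemma, fixed dilates of a disjoint subfamily cover $Z$. The sum of their squared radii is $O(\delta)$, and we pass to a finite subcover.
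\end{proof}

\subsection{Conservation Laws}
Fix a null line $E_0$, and put $x_0=\pi(E_0)$. Every $x\in N\setminus E_0$ lies on a unique null line $p(x)$ meeting $E_0$. The map $p$ is a submersion onto a 3-dimensional submanifold of $\Ein$.

Choose linear coordinates in which $h(x,x)=\operatorname{Im}(x^1\bar x^3+x^2\bar x^4)$, $E_0=\{x^3=x^4=0\}$ and $x_0=[1:0:0:0]$. On $\PP\setminus x_0^\perp$ write
\[x=[a:\zeta:1:w],\qquad u=a+\bar w\zeta.\]
Then $h(x,x)=\operatorname{Im}u$. The level sets of $w$ are the planes $y(w)^\perp$, where $y(w)=(-\bar w,1,0,0)$ runs through $E_0\setminus\{x_0\}$. In this chart $p$ is the projection $(u,w,\zeta)\mapsto(u,w)\in\R\times\C$.

By Lemma \ref{lem: spread}, $\Lambda\setminus\{x_0\}$ is the graph of a continuous function $\zeta=f(u,w)$ on $\R\times\C$. In particular, $\Lambda$ is a topological 3-sphere in the 5-manifold $N$, so it does not separate $N$ even locally.

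A form $\beta$ on an open subset of $N\setminus E_0$ is \emph{semibasic} if it is annihilated by the tangent vectors to the fibres of $p$. Substituting $\zeta=f$ in its coefficients gives a continuous form $\beta_\Lambda$ on an open subset of $\R\times\C$.

\begin{lem}\label{lem: closed}
Let $\beta$ be a smooth semibasic 2-form such that $d\beta$ is the restriction to $N$ of a smooth $(3,0)$-form. Then $\beta_\Lambda$ is closed in the sense of distributions.
\end{lem}
\begin{proof}
Let $\chi$ be a test function and let $Z=\pi(\supp\chi)$. Suppose that $\gamma$ is $c_0$-aligned with $x\in Z$, and put $y=\gamma^{-1}x$. By \eqref{eq: rho} we have $\rho(y,\gamma^{-1}x_0)\geq c_0\rho(x,x_0)$. So $y$ stays at a definite distance from the null line $\gamma^{-1}E_0$, whose projection is $p_\gamma=\gamma^{-1}p\gamma$.

By compactness and the uniform continuity of $\pi$, there are a Riemannian ball $U\subseteq N$ about $y$ and a ball $W$ about $p_\gamma(y)$ in the base of $p_\gamma$ with the following properties. Their radii, and all bounds, are independent of $x$ and $\gamma$.
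\begin{itemize}
\item On $U$ we have $|\gamma y'|\geq c_0\|\gamma\|/2$, and $p_\gamma$ is a submersion with uniform bounds.
\item There is a smooth section $\iota:W\to U$ with bounded derivative. For every $E\in W$, a path of bounded length in $E\cap U$ joins $\iota(E)$ to $\pi(E)$.
\end{itemize}
If $\|\gamma\|$ is large, then $\gamma U$ is small by (A1), so $\beta'=\gamma^*\beta$ is defined on $U$. The complex Jacobian of $\gamma$ on $\PP$ has modulus $|\gamma y'|^{-4}$ at $y'$. Since $d\beta$ has type $(3,0)$, we get $|d\beta'|\leq C\|\gamma\|^{-4}$ on $U$.

The Lie derivative of $\beta'$ along a vertical vector field is the contraction of $d\beta'$ with that field. Hence the values of $\beta'$ along $\pi$ and along $\iota$ differ by at most $C\|\gamma\|^{-4}$. Applying Stokes' theorem to $\iota^*\beta'$, we find for every Lipschitz function $\psi$ supported in $\gamma W$ that
\begin{equation}\label{eq: local}
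\Big|\int d\psi\wedge\beta_\Lambda\Big|\leq C\,\|\gamma\|^{-4}\,\|\psi\circ\gamma\|_{\mathrm{Lip}}.
\end{equation}

Choose a function $0\leq\varphi\leq1$ supported in $\gamma W$ such that $\varphi\circ\gamma$ is uniformly Lipschitz and equals $1$ on the ball of half the radius. By \eqref{eq: balls}, $\varphi\circ p=1$ on $B(x,\varepsilon\|\gamma\|^{-2})$ for a fixed $\varepsilon>0$.

Now cover $Z$ as in Lemma \ref{lem: cover}. Use (A2) to choose $\gamma_i$ aligned with $x_i$ such that $r_i\leq\varepsilon\|\gamma_i\|^{-2}\leq r_i/c_0$, and number them by increasing norm. Let $\varphi_i$ be the corresponding functions, put $\varphi_0=0$, and define
\[\psi_i=\chi\cdot\big(\max_{j\leq i}\varphi_j-\max_{j<i}\varphi_j\big).\]
Then $\sum\psi_i=\chi$ and $\supp\psi_i\subseteq\supp\varphi_i$.

Suppose that $j\leq i$ and that $E$ lies in the supports of both $\varphi_i$ and $\varphi_j$. Then $\gamma_i$ and $\gamma_j$ are $c_0/2$-aligned with $\pi(E)$. The derivative of any $g\in G$ at $y'\in\PP$ has norm at most $\|g\|/|gy'|$. So by (A3), both $\gamma_i$ and $\gamma_j^{-1}\gamma_i$ have bounded derivative at $\gamma_i^{-1}\pi(E)$. The maps they induce between the bases then have bounded derivative at $\gamma_i^{-1}E$.

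Taking a maximum does not increase local Lipschitz constants. Thus the functions $\psi_i\circ\gamma_i$ are uniformly Lipschitz. Summing \eqref{eq: local} gives $|\int d\chi\wedge\beta_\Lambda|\leq C\sum r_i^2$, and the right side is arbitrarily small.
\end{proof}

Let $P(u,w,\zeta)$ and $Q(u,w,\zeta)$ be smooth and holomorphic in $\zeta$, and assume that
\begin{equation}\label{eq: PQ}
Q_\zeta=\zeta P_\zeta,\qquad P_{\bar w}+Q_u=0.
\end{equation}
Then $\beta=(P\,du-Q\,d\bar w)\wedge dw$ satisfies $d\beta=P_\zeta\,d\zeta\wedge da\wedge dw$. Lemma \ref{lem: closed} yields
\begin{equation}\label{eq: law}
\del_{\bar w}\big(P(u,w,f)\big)+\del_u\big(Q(u,w,f)\big)=0.
\end{equation}

\subsection{Holomorphic Discs}
For $y\in N$, the null lines through $y$ form a circle in the projective line $\PP(y^\perp/y)$. This circle bounds a positive disc and a negative disc. If $y\notin\Lambda$, then $\Lambda\cap y^\perp$ is a continuous section, over this circle, of the projection from $y$.

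Let $\cU$ be the manifold of pairs $(y,l)$, where $y\in N$ and $l\subseteq y^\perp$ is a line disjoint from $\Lambda$. The pairs with $y\notin\Lambda$ and $l$ a semi-positive line through $y$ form a connected subset of $\cU$. Let $\cC^+$ be the component containing it, and define $\cC^-$ in the same way with semi-negative lines. The pairs with $y\in\Lambda$ also form a connected subset $\cU_\Lambda$, because by (A1) they are those with $y\in\Lambda$ and $y\notin l$.

\begin{lem}\label{lem: component}
One of $\cC^+$ and $\cC^-$ contains $\cU_\Lambda$.
\end{lem}
\begin{proof}
Take $y_0\in N\setminus\Lambda$ and a path of lines $l_t\subseteq y_0^\perp$ such that $l_0$ is semi-positive, $y_0\notin l_t$ for $t>0$, and $l_1$ meets $\Lambda$. Then $l_0^\perp$ is semi-negative, and $l_t$ is hyperbolic for $t>0$. Let $t_1>0$ be the first time at which $l_t$ or $l_t^\perp$ meets $\Lambda$. These two lines are disjoint and orthogonal, so by (A1) only one of them does.

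Suppose it is $l_{t_1}^\perp$. Follow the path $(y_0,l_t)$ until time $t_1$, and then move $y$ along the circle $N\cap l_{t_1}^\perp$ until it reaches $\Lambda$. This joins $\cC^+$ to $\cU_\Lambda$.

Suppose it is $l_{t_1}$. Follow the path $(y_t,l_t^\perp)$ for a continuous choice of $y_t\in N\cap l_t$, and then move $y$ along $N\cap l_{t_1}$. This joins $\cC^-$ to $\cU_\Lambda$.
\end{proof}

Changing the sign of $h$ if necessary, we assume that $\cU_\Lambda\subseteq\cC^+$.

\begin{lem}\label{lem: discs}
For every $y\in N\setminus\Lambda$, the section $\Lambda\cap y^\perp$ extends continuously to a holomorphic section $\Delta_y$ over the negative disc.
\end{lem}
\begin{proof}
For a null vector $y$, consider the 1-form $\vartheta_y=\det(x,dx,y,e)/h(e,y)$ on the hyperplane $y^\perp\subseteq V$. It does not depend on the vector $e\notin y^\perp$. Let $(y,l)\in\cU$, and let $A$ be a linear form on $V$ that cuts out $l$ in $y^\perp$. Put
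\[I(y,A)=\oint_{\Lambda\cap y^\perp}\frac{\vartheta_y}{A(x)^2}.\]
This integral only requires $\pi$ to be continuous. Indeed, parametrise the null lines through $y$ smoothly as $E_t=\langle y,e_t\rangle$, and write $\pi(E_t)=[a_te_t+a'_ty]$. Then the integrand is
\[a_t^2\,A(a_te_t+a_t'y)^{-2}\,\det(e_t,\dot e_t,y,e)\,h(e,y)^{-1}\,dt.\]
This formula shows that $I$ is continuous, holomorphic in $A$, and zero for $y\in\Lambda$. We claim that $I=0$ on $\cC^+$.

Where $A(y)\neq0$, put $M=I/A(y)$. This function is homogeneous of degree $-1$ in $\bar y$. In the coordinates attached to any null line $E_0$, we have
\[A=A_1u+\kappa\zeta+A_3+A_4w,\qquad\kappa=A(y(w))=A_2-\bar wA_1,\]
and $\vartheta_{y(w)}$ is a constant multiple of $du$. The functions
\[P=\frac1{\kappa A^2},\qquad Q=\frac{\zeta}{\kappa A^2}+\frac1{\kappa^2A}\]
satisfy \eqref{eq: PQ}, and $M(y(w),A)$ is a constant multiple of $\int_\R P(u,w,f)\,du$.

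Since $l$ misses $\Lambda$, we have $|A|\geq c(1+|u|+|f|)$ on $\Lambda$, locally uniformly in $w$. So $P=O(u^{-2})$ and $Q=O(u^{-1})$. Integrating \eqref{eq: law} in $u$ shows that $M(y(w),A)$ is holomorphic in $w$.

Thus, for fixed $A$, the function $\overline M$ is holomorphic along every null line. This includes the point of $\Lambda$ on that line, by continuity. Locally, $N$ has two foliations by null lines whose tangents span the complex tangent space. Hence $\overline M$ is a continuous CR function in any affine chart. The Levi form of $N$ is indefinite, so by Lewy's theorem \cite{Bog} it extends holomorphically to a full neighbourhood in $\PP$.

Near a point of $\Lambda$ this extension vanishes, by Lemma \ref{lem: unique}. Unique continuation holds in $y$ and in $A$, and the condition $A(y)=0$ has real codimension two. Since $\cU_\Lambda\subseteq\cC^+$, the claim follows.

Now take $E_0\ni y$, so that $y=y(w)$. The semi-positive lines through $y$ are given by $u=u_0$ with $\operatorname{Im}u_0>0$. We have $f(u,w)/u\to0$ as $|u|\to\infty$, because the corresponding point of $\Lambda$ tends to $x_0$. The claim gives $\int(u-u_0+\epsilon f)^{-2}\,du=0$ for small $\epsilon$. Differentiating once in $\epsilon$, and repeatedly in $u_0$ at $u_0=i$, we obtain
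\[\int_\R\frac{f(u,w)}{u-i}\,\frac{du}{(u-i)^{j}}=0\qquad\text{for all }j\geq2.\]
After a Cayley transform, this says that the continuous function $f/(u-i)$ on $\R\cup\{\infty\}$ has no negative Fourier coefficients. So it extends holomorphically to $\operatorname{Im}u<0$.
\end{proof}

The closed discs $\overline{\Delta_y}$ are given by Poisson integrals, so they depend continuously on $y$.

\begin{proof}[Proof of Proposition \ref{prop: surface}]\mbox{}

{\em Claim 1. We have $\Delta_y\cap x^\perp=\emptyset$ for all $x\in\Lambda$.}
For $(y,l)\in\cC^+$ with $y\notin\Lambda$, the intersection number of $\Delta_y$ and $l$ in the plane $y^\perp$ is locally constant. It vanishes when $l$ is semi-positive. These pairs form a connected set, so $\Delta_y\cap l=\emptyset$ for all of them.

If $y\notin x^\perp$, let $l=x^\perp\cap y^\perp$. The pair $(y,l)$ is joined to $(x,l)\in\cU_\Lambda$ by moving along the circle $N\cap l^\perp$. So it lies in $\cC^+$, and the claim holds. If $y\in x^\perp$, then $x^\perp\cap y^\perp$ is a null line, which misses $\Delta_y\subseteq\PP^-$.\\

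{\em Claim 2. The union $\Sigma$ of the discs $\Delta_y$, for $y\in E_0\setminus\{x_0\}$, is a smooth contractible complex surface, and $\Sigma\cup\Lambda$ is compact.}
The set $\Sigma$ is the graph of a continuous function $\zeta=F(u,w)$ on $\{\operatorname{Im}u<0\}\times\C$. This function is holomorphic in $u$ and has boundary values $f$. Taking $P=\zeta$ and $Q=\zeta^2/2$ in \eqref{eq: law} gives $f_{\bar w}+(f^2/2)_u=0$.

Pair $F_{\bar w}+FF_u$ with a test function of $w$. The result is a holomorphic function of $u$ with zero distributional boundary values. Hence $F_{\bar w}+FF_u=0$. By Cauchy's formula, $F_u$ is as regular as $F$, so elliptic regularity for $\delbar$ shows inductively that $F$ is smooth.

On the graph, the forms $d\zeta$ and $da$ are linear combinations of $du-F\,d\bar w$ and $dw$. So the graph is a complex surface.

As $y\to x_0$, the boundary of $\Delta_y$ shrinks to $x_0$, by (A1). By Claim 1, the maximum principle applies in the affine chart $\PP\setminus x^\perp$, for any $x\in\Lambda\setminus\{x_0\}$. So $\Delta_y$ shrinks to $x_0$ as well, and $\Sigma\cup\Lambda$ is compact.\\

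{\em Claim 3. The surface $\Sigma$ does not depend on $E_0$.}
Let $y\in N\setminus\Lambda$, and identify $\PP^-\cap y^\perp$ with the product of the negative disc and $\C$. The closure of the curve $\Sigma\cap y^\perp$ adds only points of $\Lambda\cap y^\perp$. On this curve, the difference between the fibre coordinate and the section $\Delta_y$ is thus a holomorphic function that tends to zero at infinity. Hence $\Sigma\cap y^\perp\subseteq\Delta_y$.

Let $E_0'$ be another null line. Every point of $\Sigma$ is orthogonal to some $y\in E_0'$, and $y\notin\Lambda$ by Claim 1. So $\Sigma$ is contained in the surface built from $E_0'$, and by symmetry the two are equal. In particular, the stabiliser of $\Lambda$ preserves $\Sigma$.\\

{\em Claim 4. The surface $\Sigma$ is spacelike.}
Let $\Pi_z\subseteq V$ be the three-dimensional subspace tangent to $\Sigma$ at $z$. If $h$ is not positive definite on $\Pi_z\cap z^\perp$, this space contains a null vector $y$, because $z^\perp$ has signature $(+,+,-)$. By Claim 1, $y\notin\Lambda$. Choose $E_0\ni y$. Then the tangent line through $z$ and $y$ is a fibre of the projection to $(u,w)$. This is impossible, since $\Sigma$ is a smooth graph.\\

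By Claim 4, $z\mapsto z\oplus\Pi_z^\perp$ is an equivariant map to the space of negative definite planes, which is the symmetric space of $G$. So $\Gamma$ acts properly on $\Sigma$, and it acts freely because it is torsion-free. The quotient is an aspherical 4-manifold whose fundamental group has cohomological dimension $4$. It is therefore compact.
\end{proof}

\section{Vanishing of the First Cohomology}\label{sec: van}
Let $S=\Gamma\backslash\Sigma$. The flat bundle on $S$ with fibre $V$ has holomorphic subbundles $L\subset\Pi$, with fibres $z$ and $\Pi_z$. We have $\Pi/L=T\otimes L$, and we put $R=V/\Pi$. The signs of $h$ on the three graded pieces are $-,+,-$, and derivatives of sections of $L$ lie in $\Pi$. So this is a polarised complex variation of Hodge structure, with Higgs bundle
\[\cH=L\;\oplus\;(T\otimes L)\;\oplus\;R.\]
The first component of $\theta$ is the identity. The second is the second fundamental form $b\in H^0(S,\operatorname{Sym}^2\Omega\otimes RL^{-1})$. Taking determinants gives $K=L^3R$.

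Give $T=\Hom(L,\Pi/L)$ the induced metric $\omega$, and put $\sigma(v,\bar v)=|b(v,\cdot)|^2$. By \eqref{eq: hitchin}, the curvature of $L$ is $\omega$, the curvature of $R$ is $-\sigma$, and the curvature of $T$ is
\begin{equation}\label{eq: gauss}
\mathcal R(v,\bar v,v',\bar v')=-|v|^2|v'|^2-|\langle v,v'\rangle|^2+|b(v,v')|^2.
\end{equation}
In particular, $\omega$ and $\sigma$ are closed, $L$ is ample, and $S$ is projective. The first equation in \eqref{eq: hitchin} shows that $\nabla b$ is symmetric in its three arguments.

At each point there is a unitary basis $e_1,e_2$ of $T$ in which $b=\operatorname{diag}(s_1,s_2)$, with $s_1\geq s_2\geq0$. The eigenvalues of $\sigma$ are $s_1^2$ and $s_2^2$. The next three lemmas show that Lemma \ref{lem: kodaira} applies to $R^{-1}$, with curvature $\sigma$, and to $LR$, with curvature $\omega-\sigma$.

\begin{lem}\label{lem: bound}
We have $s_1\leq1$ and $s_2<1$ everywhere.
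\end{lem}
\begin{proof}
We may assume $b\neq0$. Let $v$ maximise $|b(v,v)|$ on the unit tangent bundle, so that we can take $e_1=v$ at that point. Extend $v$ to a local holomorphic vector field with $\nabla v=0$ at the point. The function $\log(|b(v,v)|^2/|v|^4)$ has a maximum there. By \eqref{eq: gauss}, its complex Hessian in the direction $v$ is
\[(1+s_1^2)+2(-2+s_1^2)=3(s_1^2-1).\]
Hence $s_1\leq1$.

The determinant of $b$ is a holomorphic section of $(LR)^4$ with norm $s_1s_2$. Where it is non-zero, the function $\phi=\log(s_1s_2)\leq0$ satisfies
\[\tr_\omega i\del\delbar\phi=2(s_1^2+s_2^2-2)\geq4(s_1s_2-1)\geq4\phi.\]
Suppose $s_2=1$ somewhere. The strong maximum principle then gives $s_1=s_2=1$ everywhere. So $b:T\to\Omega\otimes RL^{-1}$ is a holomorphic isometry, and hence parallel. Its two isotropic line fields on $\Sigma$ are orthogonal and parallel. By de Rham's theorem, $\Sigma$ is a Riemannian product of two complete contractible surfaces. This contradicts the hyperbolicity of $\Gamma$.
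\end{proof}

\begin{lem}\label{lem: sigma}
The form $\sigma$ is positive at some point.
\end{lem}
\begin{proof}
If $b$ were identically zero, $\Sigma$ would lie in a $\Gamma$-invariant plane. So $b\neq0$.

Suppose that $s_2$ vanishes identically, and put $g=|b|^2=s_1^2$. Where $g>0$, the kernel of $b$ is a holomorphic line subbundle $\mathcal F\subseteq T$. Give $\mathcal Q=T/\mathcal F$ the quotient metric, with curvature form $\Theta_{\mathcal Q}$. Then $b$ is a holomorphic isomorphism $\mathcal Q^2\to RL^{-1}$ of squared norm $g$, so
\[i\del\delbar\log g=2\Theta_{\mathcal Q}+\omega+\sigma.\]
The form $\sigma$ is $g$ times the quotient metric. It is closed with kernel $\mathcal F$, so it defines a metric on $\mathcal Q$ that is flat along the leaves of $\mathcal F$. Thus $\Theta_{\mathcal Q}=i\del\delbar\log g$ on $\mathcal F$. The two equations together give $i\del\delbar\log g=-\omega$ on $\mathcal F$.

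For $\epsilon>0$, Stokes' theorem now gives
\[0=\int_Si\del\delbar\log(g+\epsilon)\wedge\sigma=-\int_S\frac{g}{g+\epsilon}\,\omega\wedge\sigma+\int_{\{g>0\}}\frac{\epsilon}{g(g+\epsilon)^2}\,i\del g\wedge\delbar g\wedge\sigma.\]
Both $|\del g|^2$ and $|\sigma|$ are $O(g)$. So the last integrand is $O(\epsilon g/(g+\epsilon)^2)$, which tends to zero boundedly as $\epsilon\to0$. Hence $\int_S\omega\wedge\sigma=0$, which contradicts $b\neq0$.
\end{proof}

\begin{lem}\label{lem: omega-sigma}
The form $\omega-\sigma$ is semipositive, and it is positive at some point.
\end{lem}
\begin{proof}
Semipositivity is Lemma \ref{lem: bound}. Suppose that $s_1=1$ everywhere, and take a point where $s_2$ is maximal. By the last two lemmas, $0<s_2<1$ there. So $s_1$ and $s_2$ are smooth nearby, and both have vanishing gradient at the point. This gives $(\nabla b)(e_1,e_1)=(\nabla b)(e_2,e_2)=0$. Since $\nabla b$ is symmetric, $\nabla b=0$ at the point.

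Put $k_j=1+s_2^2+2\mathcal R(e_2,\bar e_2,e_j,\bar e_j)$. By the Bochner formula, the complex Hessians of $|b|^2$ and $|\det b|^2$ in the direction $e_2$ are
\[k_1+s_2^2k_2\qquad\text{and}\qquad s_2^2(k_1+k_2).\]
These are equal, because $1-|b|^2+|\det b|^2=(1-s_1^2)(1-s_2^2)$ vanishes identically. So $k_1(1-s_2^2)=0$. But $k_1=s_2^2-1$ by \eqref{eq: gauss}, which contradicts $s_2<1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: rigid}]
The complexification of $H^1(\Gamma,\mathfrak{su}(2,2))$ is the first cohomology of $S$ with values in the flat bundle $\End V/\C$. This bundle is a real variation of Hodge structure of weight zero. Its Higgs bundle is $\fg=\End\cH/\mathcal O_S=\bigoplus_{|j|\leq2}\fg^j$. By Hodge symmetry, it suffices to show that $\mathbb H^1(C_j(\fg))=0$ for $j=-2,-1,0$.\\

{\em Weight $-2$.} The complex is the line bundle $RL^{-1}$ in degree zero. Its dual has curvature $\omega+\sigma>0$, so its first cohomology vanishes by Kodaira's theorem.\\

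{\em Weight $-1$.} The complex is
\[T\;\oplus\;(\Omega\otimes RL^{-1})\longrightarrow\Omega\otimes RL^{-1}.\]
The second summand maps isomorphically onto the target, so $\mathbb H^1=H^1(S,T)$.

The lowest graded piece of $\bigwedge^2\cH$ is $T\otimes LR$. Placed in degree zero, it is one of the complexes $C_j(\bigwedge^2\cH)$. By Lemma \ref{lem: omega-sigma}, we may apply Lemma \ref{lem: kodaira} to $\bigwedge^2\cH$ with $A=LR$. This gives $H^1(S,T)=0$.\\

{\em Weight $0$.} The Higgs field vanishes on $R$. So $\Hom(\cH,R)=\cH^*\otimes R$ embeds in $\fg$ as a graded Higgs subbundle. The quotient of $C_0(\fg)$ by the corresponding subcomplex is
\[\big(\End L\oplus\End(T\otimes L)\big)/\mathcal O_S\longrightarrow\Omega\otimes T.\]
Up to sign, this map is $(c,X)\mapsto X-c$, which is an isomorphism. Hence $\mathbb H^1(C_0(\fg))$ is a summand of the first hypercohomology of the Dolbeault complex of $\cH^*\otimes R$. By Lemma \ref{lem: sigma}, we may apply Lemma \ref{lem: kodaira} to $\cH^*$ with $A=R^{-1}$. So this group vanishes too.\\

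Thus $H^1(\Gamma,\mathfrak{so}(4,2))=0$. Local rigidity follows by Weil's criterion \cite{Wei}.
\end{proof}

\section{Integrality and Finiteness}
We use the following theorem.

\begin{thm}[Esnault--Groechenig \cite{EG}]\label{thm: EG}
Let $\mathbb V$ be an irreducible complex local system with finite determinant on a smooth projective variety $X$. If the first cohomology of $X$ with values in the traceless endomorphisms of $\mathbb V$ vanishes, then $\mathbb V$ is defined over the ring of integers of a number field.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm: arith}]
For the first part, pass to a torsion-free subgroup of finite index that lifts to $G$. By Theorems \ref{thm: rigid} and \ref{thm: EG}, the representation of $\pi_1(S)$ on $V$ is defined over the integers of a number field. So the eigenvalues on $V$ and on $\R^{4,2}$ are algebraic integers. Every element of the original group has a power in this subgroup, so its eigenvalues are algebraic integers as well.

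Every Galois conjugate of this representation is again irreducible and rigid. By Simpson \cite[Lemma 4.5]{Sim92}, it underlies a polarised complex variation of Hodge structure, so it preserves a Hermitian form. Its adjoint traces $|\tr\gamma|^2-1$ are therefore real. Hence the number field $k$ generated by the adjoint traces is totally real.

By Vinberg \cite{Vin}, a Zariski dense subgroup of an adjoint semisimple group whose adjoint traces lie in $\mathcal O_k$ is virtually contained in $\mathbf G(\mathcal O_k)$, for a $k$-form $\mathbf G$. Here $\mathbf G(\mathcal O_k)$ is a lattice in a group of real rank at least two, so it contains $\Z^2$. Since $\Gamma$ is hyperbolic, the index is infinite.

For the second part, let $\Gamma\subseteq SO_0(4,2)$ be torsion-free. It acts on $\PP$, and it preserves the surface $\Sigma$ that Proposition \ref{prop: surface} attaches to a subgroup of finite index. The quotient $\Gamma\backslash\Sigma$ is a smooth compact surface with $c_2=\chi(\Gamma)\leq C$. Its canonical bundle has curvature $3\omega-\sigma>0$, so it is ample. Also $c_1^2\leq3C$ by the Miyaoka--Yau inequality.

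Such surfaces fall into finitely many deformation types \cite{Gie}. So there are only finitely many possibilities for the abstract group $\Gamma$. For each of them, the representations with $H^1(\Gamma,\mathfrak{so}(4,2))=0$ form a semialgebraic set, in which conjugacy classes are open by \cite{Wei}. This set has finitely many components, and hence finitely many conjugacy classes. By Theorem \ref{thm: rigid}, it contains all the representations in question.
\end{proof}

\begin{rem}
A Zariski dense $\Gamma$ is never abstractly commensurable with a lattice of $U(2,1)$. To see this, put $\lambda=c_1(L)$ and $\nu=-c_1(R)$. From $K=L^3R$ and the vanishing of $\operatorname{ch}_2(\cH)$, we get
\[3\operatorname{sign}(S)=(3\lambda+\nu)(\lambda-\nu)>0,\qquad\chi(S)-3\operatorname{sign}(S)=2\nu^2>0,\]
where the inequalities come from Lemmas \ref{lem: omega-sigma} and \ref{lem: sigma}. A compact ball quotient has $\chi=3\operatorname{sign}$, so it is not homotopy equivalent to a finite cover of $S$.
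\end{rem}

\begin{thebibliography}{99}
\bibitem{Ara} D.~Arapura, Kodaira--Saito vanishing via Higgs bundles in positive characteristic. \emph{J. Reine Angew. Math.} 755 (2019).
\bibitem{BBD} T.~Barbot, F.~Bonsante, J.~Danciger, W.~Goldman, F.~Gu\'eritaud, F.~Kassel, K.~Krasnov, J.-M.~Schlenker and A.~Zeghib, Some open questions on anti-de Sitter geometry. arXiv:1205.6103.
\bibitem{BPS} J.~Bochi, R.~Potrie and A.~Sambarino, Anosov representations and dominated splittings. \emph{J. Eur. Math. Soc.} 21 (2019).
\bibitem{Bog} A.~Boggess, \emph{CR manifolds and the tangential Cauchy--Riemann complex}. CRC Press, 1991.
\bibitem{DH} P.~Dolbeault and G.~Henkin, Cha\^ines holomorphes de bord donn\'e dans $\C P^n$. \emph{Bull. Soc. Math. France} 125 (1997).
\bibitem{EG} H.~Esnault and M.~Groechenig, Cohomologically rigid local systems and integrality. \emph{Selecta Math.} 24 (2018).
\bibitem{Fil} S.~Filip, Uniformization of some weight 3 variations of Hodge structure, Anosov representations, and Lyapunov exponents. arXiv:2110.07533.
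\bibitem{Gie} D.~Gieseker, Global moduli for surfaces of general type. \emph{Invent. Math.} 43 (1977).
\bibitem{Gol} W.~Goldman, Nonstandard Lorentz space forms. \emph{J. Differential Geom.} 21 (1985).
\bibitem{HL} R.~Harvey and H.~B.~Lawson, On boundaries of complex analytic varieties, I. \emph{Ann. of Math.} 102 (1975).
\bibitem{Kas} F.~Kassel, Deformation of proper actions on reductive homogeneous spaces. \emph{Math. Ann.} 353 (2012).
\bibitem{KT} F.~Kassel and N.~Tholozan, Sharpness of proper and cocompact actions on reductive homogeneous spaces. arXiv:2410.08179.
\bibitem{Kli96} B.~Klingler, Compl\'etude des vari\'et\'es lorentziennes \`a courbure constante. \emph{Math. Ann.} 306 (1996).
\bibitem{Kli11} B.~Klingler, Local rigidity for complex hyperbolic lattices and Hodge theory. \emph{Invent. Math.} 184 (2011).
\bibitem{Kul} R.~Kulkarni, Proper actions and pseudo-Riemannian space forms. \emph{Adv. Math.} 40 (1981).
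\bibitem{PR} R.~Penrose and W.~Rindler, \emph{Spinors and space-time, Vol.~2}. Cambridge University Press, 1986.
\bibitem{PSW} M.~B.~Pozzetti, A.~Sambarino and A.~Wienhard, Anosov representations with Lipschitz limit set. \emph{Geom. Topol.} 27 (2023).
\bibitem{Pra} G.~Prasad, $\R$-regular elements in Zariski-dense subgroups. \emph{Quart. J. Math.} 45 (1994).
\bibitem{Rag} M.~S.~Raghunathan, On the first cohomology of discrete subgroups of semisimple Lie groups. \emph{Amer. J. Math.} 87 (1965).
\bibitem{Sim88} C.~Simpson, Constructing variations of Hodge structure using Yang--Mills theory and applications to uniformization. \emph{J. Amer. Math. Soc.} 1 (1988).
\bibitem{Sim92} C.~Simpson, Higgs bundles and local systems. \emph{Publ. Math. IH\'ES} 75 (1992).
\bibitem{Vin} \`E.~B.~Vinberg, Rings of definition of dense subgroups of semisimple linear groups. \emph{Math. USSR Izv.} 5 (1971).
\bibitem{Wei} A.~Weil, Remarks on the cohomology of groups. \emph{Ann. of Math.} 80 (1964).
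\bibitem{Zeg} A.~Zeghib, On closed anti de Sitter spacetimes. \emph{Math. Ann.} 310 (1998).
\bibitem{Zuc} S.~Zucker, Hodge theory with degenerating coefficients: $L_2$ cohomology in the Poincar\'e metric. \emph{Ann. of Math.} 109 (1979).
\end{thebibliography}

\end{document}
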